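\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Singular manifolds for dissipative equations]{Singular manifolds and the Fourier spectrum for a class of dissipative equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gevrey estimates bound the radius of analyticity of solutions to dissipative equations from below. In this paper we study what happens at the exact radius. We consider a class of periodic equations in any dimension, with dissipation of order $\kappa$, which includes the Kuramoto--Sivashinsky, Cahn--Hilliard and nonlinear heat equations. For every spatially nonconstant solution, outside a closed set of times of Hausdorff dimension at most $1/\kappa$, we prove that the nearest complex singularities lie on holomorphic hypersurfaces in space-time and have a universal exponent and amplitude. In one dimension this gives the exact asymptotics of the Fourier coefficients, and so proves the ansatz of the analyticity strip method. For the Navier--Stokes equations we prove a lower bound on the strength of the singularities of every solution that is not entire. It shows that, outside a set of times of dimension at most $1/2$, an energy spectrum of the form $K^\chi e^{-2\rho K}$ must have $\chi\ge0$ in three dimensions and $\chi\ge1/2$ in two.
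\end{abstract}

\maketitle

\section{INTRODUCTION}

Solutions of the Navier--Stokes equations, and of many other dissipative equations, become analytic in space. Their Fourier spectrum then decays exponentially, and the rate of decay, which is the radius of analyticity, serves as a dissipation length. The Gevrey norm method of Foias and Temam \cite{FT} gives lower bounds for this radius. It was extended to analytic nonlinearities by Ferrari and Titi \cite{FeT}, and to fractional dissipation and critical $L^p$-based spaces by Bae and Biswas \cite{BB}, whose paper is our starting point. Refined lower bounds are in \cite{HS,CGZ}, and complex times are treated in \cite{AT}. Upper bounds were obtained recently in \cite{CLNZ} for special solutions of model equations.

These results do not say which singularities limit the radius, or how the spectrum of a general solution actually decays. We address both questions for equations
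\begin{equation}\label{eq}
u_t+Lu=G(u),\qquad x\in\T^d=(\R/2\pi\Z)^d,
\end{equation}
where $L$ is dissipative of order $\kappa$ and $G$ is a polynomial nonlinearity. No smallness or genericity is assumed.

\subsection*{Complex singularities}
Balancing the leading terms of \eqref{eq} suggests that a singular solution behaves like a fixed negative power of the distance to a holomorphic hypersurface, the \emph{singular manifold}. This is the premise of the Painlev\'e test of Weiss, Tabor and Carnevale \cite{WTC}. Solutions with a prescribed singular manifold are constructed in \cite{KL,KS}. The converse asks whether the singularities of a given real solution are of this kind. To our knowledge it has been established only in special situations: for Burgers' equation through the Cole--Hopf formula (see \cite{We}), for travelling waves \cite{Le}, and for particular initial value problems at small times \cite{CT}. For the nonlinear heat equation there is a detailed formal and numerical study \cite{FKW}. For the Kuramoto--Sivashinsky equation, even steady solutions appear numerically to have fractal natural boundaries \cite{TF}. Theorem \ref{thm:main} proves the converse for the nearest singularities, in any dimension.

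\subsection*{Decay of the spectrum}
The analyticity strip method of Sulem, Sulem and Frisch \cite{SSF} detects singularities by fitting Fourier coefficients to a power of $k$ times an exponential; see also \cite{FM} and the survey \cite{CGSS}. Theorem \ref{thm:fourier} proves this form in one dimension and identifies the exponent and the constant. For turbulence, Kraichnan \cite{Kr} predicted an exponential energy spectrum with prefactor $K^3$. Numerical fits have given exponents of both signs \cite{Chen,Sch}. Theorem \ref{thm:ns} gives a rigorous lower bound for this exponent.

The proofs begin with an idea of Hartogs: the radius of analyticity is a superharmonic function of complex time. At most times it therefore varies too slowly to be seen at the parabolic scale, and blow-ups at a singularity solve an ordinary differential equation in a half-plane. We classify these solutions, including those of the nonintegrable third order equation that arises from the Kuramoto--Sivashinsky equation. An improvement of flatness argument, in the tradition of De Giorgi, then produces the singular manifold. The use of rescaling and Liouville theorems follows \cite{GS}, and the overall scheme is analogous to the study of blow-up curves for wave equations in \cite{MZ}.

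Section 2 contains the main results and Section 3 their applications. The proofs are in Sections 4 and 5. Two elementary estimates are placed in the Appendix.

\section{MAIN RESULTS}

Throughout, $I$ is an open interval, and a \emph{solution} is a real $C^\infty$ solution on $I\times\T^d$. We write $u=\sum_k\hat u_k(t)e^{ik\cdot x}$, $\Lambda=(-\Delta)^{1/2}$ and $z=x+iy$. The dot product on $\C^d$ is bilinear, powers are principal branches, and $(s)_a=s(s+1)\cdots(s+a-1)$. The radius of analyticity is
\[
\rho(t)=\liminf_{|k|\to\infty}\frac1{|k|}\log\frac1{|\hat u_k(t)|}.
\]
It is the radius of the largest tube $\{|\im z|<\rho\}$ to which $u(t,\cdot)$ extends holomorphically. We call the boundary of this tube its \emph{edge}.

\subsection{Scalar equations}
Let $\kappa\ge2$ be even. Let $L=(-\Delta)^{\kappa/2}+L'$, where $L'$ is a differential operator of order less than $\kappa$ with real constant coefficients. Let $P$ be a real polynomial of degree $n\ge2$ with leading coefficient $p$. We consider three types of nonlinearity:
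\begin{itemize}
\item[(A)] $G(u)=\Delta^{m/2}P(u)$, with $m=\kappa-2$ and any $d$;
\item[(B)] $G(u)=\partial_x^mP(u)$, with $0\le m\in\{\kappa-1,\kappa-3\}$ and $d=1$;
\item[(C)] $G(u)=p\,\nabla u\cdot\nabla u$, with $p\in\R\setminus\{0\}$, $\kappa=4$, $m=n=2$ and any $d$.
\end{itemize}
The scaling exponent is
\[
s=\frac{\kappa-m}{n-1}.
\]
We call $A\in\C$ an \emph{amplitude} if $i^mpA^{n-1}=(s)_{\kappa-m}$ in cases (A) and (B), or if $A=-30/p$ in case (C).

Near a point $z_0=x_0-i\rho(t_0)e$ of the edge, where $|e|=1$, we use the coordinates
\begin{equation}\label{coord}
z=z_0+z'+iwe,\qquad e\cdot z'=0,\quad w\in\C .
\end{equation}
Thus $\re w$ increases into the tube. In case (B) we describe only the lower edge, $e=1$. The upper edge is its mirror image, since $u(\bar t,\bar z)=\overline{u(t,z)}$.

\begin{theorem}\label{thm:main}
Let $u$ be a solution of \eqref{eq} of type (A), (B) or (C) which is not independent of $x$. There is a relatively closed set $E\subset I$, of Hausdorff dimension at most $1/\kappa$, such that $\rho$ is finite and locally Lipschitz on $I\setminus E$. Moreover, for each $t_0\in I\setminus E$ and each point $z_0$ of the edge, one of the following holds.
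\begin{itemize}
\item[(i)] The function $u$ extends holomorphically to a neighborhood of $(t_0,z_0)$.
\item[(ii)] There are an amplitude $A$ and a function $\gamma(t,z')$, holomorphic near $(t_0,0)$ and vanishing there, with the following property. Put $\phi=w-\gamma(t,z')$. Near $(t_0,z_0)$, the function $u$ extends holomorphically to the set $\{\phi\ne0,\ |\arg\phi|<3\pi/4\}$, and there
\begin{equation}\label{profile}
u=\big(A+o(1)\big)\,(1-\nabla\gamma\cdot\nabla\gamma)^{s/2}\,\phi^{-s}\qquad\text{uniformly as }\phi\to0 .
\end{equation}
\end{itemize}
Here $\nabla\gamma$ is the gradient in $z'$. Alternative (ii) occurs for at least one $z_0$.
\end{theorem}

\begin{theorem}\label{thm:fourier}
Suppose in addition that $d=1$. Every $t_0\in I\setminus E$ has a neighborhood on which there are real analytic functions $z_1(t),\dots,z_J(t)$, with values in the lower half-plane and distinct modulo $2\pi$, and amplitudes $A_1,\dots,A_J$, such that $\rho(t)=\min_j|\im z_j(t)|$ and
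\begin{equation}\label{asym}
\hat u_k(t)=\frac{k^{s-1}}{\Gamma(s)}\sum_{j=1}^J\big(A_j+o(1)\big)e^{-ikz_j(t)}\qquad\text{as }k\to+\infty,
\end{equation}
uniformly in $t$. In particular, $\rho$ is piecewise real analytic on $I\setminus E$.
\end{theorem}

\begin{remark}
The set $E$ can be nonempty. Let $\Theta=\frac92+4e^{-t}\cos x+\frac12e^{-4t}\cos2x$. Then $u=\Theta_x/\Theta$ solves $u_t-u_{xx}=(u^2)_x$ for $t$ near $0$. Since $\Theta(0,x)=(2+\cos x)^2$, the poles of $u(0,\cdot)$ have residue $2$, whereas \eqref{profile} gives residue $1$. We do not know whether the bound $1/\kappa$ is optimal, or how far the restriction $\kappa-m\le3$ can be relaxed.
\end{remark}

\subsection{Incompressible flows}
Consider the Navier--Stokes equations
\begin{equation}\label{ns}
u_t-\Delta u+\mathbb P\,\nabla\cdot(u\otimes u)=f,\qquad\nabla\cdot u=0,\qquad d=2,3 .
\end{equation}
Here $\mathbb P$ is the Leray projector and $u$ has mean zero. The force $f$ is independent of time, divergence free, entire and of mean zero; for instance, it may be zero or a trigonometric polynomial. The energy spectrum is $\mathcal E(K,t)=\sum_{K\le|k|<K+1}|\hat u_k(t)|^2$.

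\begin{theorem}\label{thm:ns}
Let $u$ be a solution of \eqref{ns}. Either $u(t,\cdot)$ is entire for every $t\in I$, or there is a set $E\subset I$ of Hausdorff dimension at most $1/2$ such that, for $t\in I\setminus E$, we have $\rho(t)<\infty$ and
\begin{equation}\label{nslower}
\liminf_{\delta\to0^+}\ \delta^{(5-d)/2}\sum_ke^{2(\rho(t)-\delta)|k|}|\hat u_k(t)|^2>0 .
\end{equation}
In particular,
\begin{equation}\label{nsspec}
\limsup_{K\to\infty}\ K^{-(3-d)/2}e^{2\rho(t)K}\mathcal E(K,t)>0 .
\end{equation}
The same dichotomy holds for mean zero solutions of the quasi-geostrophic equation $u_t+\Lambda^\kappa u+\nabla\cdot(u\,\nabla^\perp\Lambda^{-1}u)=0$ on $\T^2$ with $5/4<\kappa\le2$. In that case the dimension bound is $1/\kappa$, and the power of $\delta$ in \eqref{nslower} is $2\kappa-5/2$.
\end{theorem}

\begin{remark}
The first alternative does occur, for shear flows and Beltrami flows. The theorem applies to a Leray solution on each of its intervals of regularity. It concerns the limit $K\to\infty$ at a fixed time, so it does not contradict fits to averaged spectra over a finite range. We do not prove an upper bound, or an analogue of Theorem \ref{thm:main}, for \eqref{ns}.
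\end{remark}

\section{APPLICATIONS: EXACT DECAY RATES}

Theorem \ref{thm:main} covers the following equations. The last one governs the slope in the surface growth model.
\[
\begin{array}{l|c|c|c}
\text{equation}&d&s&\text{amplitudes}\\ \hline
u_t+u_{xxxx}+u_{xx}+uu_x=0&1&3&A=120i\\
u_t+\Delta^2u+\Delta u+\frac12|\nabla u|^2=0&\text{any}&2&A=60\\
u_t+\Delta^2u=\Delta(u^3-u)&\text{any}&1&A=\pm i\sqrt2\\
u_t-\Delta u=u^n&\text{any}&2/(n-1)&A^{n-1}=s(s+1)\\
u_t-u_{xx}=(u^n)_x&1&1/(n-1)&A^{n-1}=-is\\
u_t+u_{xxxx}+(u^2)_{xxx}=0&1&1&A=-i
\end{array}
\]
For example, let $u$ be any nonconstant solution of the Kuramoto--Sivashinsky equation in the first row. Outside a closed set of times of dimension at most $1/4$, its nearest singularities are finite in number modulo $2\pi$. Near each of them $u\sim120(z-z_j(t))^{-3}$, and
\[
\hat u_k(t)=\sum_j\big(60i+o(1)\big)k^2e^{-ikz_j(t)} .
\]

Gevrey regularity is used in \cite{BB} to bound derivatives of order $\beta$ by $C^\beta\beta^\beta$, and is a standard tool for bounding spectral truncation errors. For periodic solutions in one dimension we obtain the exact behavior of both quantities.

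\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:fourier}, fix $t\in I\setminus E$. Let $\rho=\rho(t)$, and let $J_0$ be the number of indices $j$ with $|\im z_j(t)|=\rho$. There are $c,C>0$ such that, for large $K$,
\[
cK^{s-1}e^{-\rho K}\le\Big(\sum_{|k|>K}|\hat u_k(t)|^2\Big)^{1/2}\le CK^{s-1}e^{-\rho K}.
\]
Moreover, if $|A|$ is the common modulus of the amplitudes, then
\[
\|\Lambda^\beta u(t)\|_{L^2}^2\sim\frac{4\pi J_0|A|^2}{\Gamma(s)^2}\,\frac{\Gamma(2\beta+2s-1)}{(2\rho)^{2\beta+2s-1}}\qquad\text{as }\beta\to\infty .
\]
\end{cor}

\section{PROOFS OF MAIN RESULTS}

\subsection{The radius of analyticity in complex time}
This subsection applies to all the equations of Section 2. Each has the form \eqref{eq}, where $L$ has symbol $|k|^\kappa+O(1+|k|^{\kappa-1})$ with $\kappa>1$. We use the two norms
\[
\|f\|_{\sigma,1}=\sum_k(1+|k|)e^{\sigma|k|}|\hat f_k|,\qquad
\|f\|_{\sigma,2}=\Big(\sum_ke^{2\sigma|k|}|\hat f_k|^2\Big)^{1/2}.
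\]
For the equations of Section 2.2 we work with mean zero functions, which are divergence free in the case of \eqref{ns}. Put $\Sigma_T=\{0<|t|<T,\ |\arg t|<\pi/4\}$. The first lemma is the Gevrey estimate of \cite{FT,BB} in the form that we need.

\begin{lemma}\label{lem:gev}
Let $\|\cdot\|_\sigma$ be one of the two norms. Let $\sigma_0\ge0$, with $\sigma_0>0$ for the second norm. Suppose that $0\le b<\kappa$, and that for $\sigma_0\le\sigma\le\sigma_0+1$ we have $\|G(0)\|_\sigma\le C_0$ and
\begin{equation}\label{lip}
\|(I+\Lambda)^{-b}(G(g)-G(h))\|_\sigma\le C_0(1+\|g\|_\sigma+\|h\|_\sigma)^{n-1}\|g-h\|_\sigma .
\end{equation}
Let $M=1+\|u(t_0)\|_{\sigma_0}<\infty$ and $T=cM^{-\kappa(n-1)/(\kappa-b)}$. Then the functions $\hat u_k(t_0+t)$ extend holomorphically to $\Sigma_T$, and
\[
|\hat u_k(t_0+t)|\le CMe^{-(\sigma_0+|t|^{1/\kappa})|k|} .
\]
The constants $c,C>0$ depend only on $L$, $b$, $n$ and $C_0$.
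\end{lemma}

\begin{proof}
For $t\in\Sigma_1$, the symbol of $(I+\Lambda)^be^{|t|^{1/\kappa}\Lambda}e^{-tL}$ is bounded by $C|t|^{-b/\kappa}$, and the same holds with $b=0$. Consider the Banach space of functions $v$ whose Fourier coefficients are holomorphic in $\Sigma_T$, with norm $\sup_t\|v(t)\|_{\sigma_0+|t|^{1/\kappa}}$. Define
\[
(Sv)(t)=e^{-tL}u(t_0)+\int_0^te^{-(t-t')L}G(v(t'))\,dt',
\]
the integral being taken along the segment. The norm of $S0$ is at most $CM$. Since $|t|^{1/\kappa}\le|t'|^{1/\kappa}+|t-t'|^{1/\kappa}$, the Lipschitz constant of $S$ on the ball of radius $2CM$ is at most $C'T^{1-b/\kappa}M^{n-1}$. Hence $S$ is a contraction of this ball if $c$ is small. For real $t$ the fixed point equals $u(t_0+t)$, by uniqueness of mild solutions that are bounded in $\|\cdot\|_{0,1}$.
\end{proof}

The first norm is an algebra norm. So \eqref{lip} holds for it with $\sigma_0=0$, with $b=m$ in cases (A) and (B), and with $b=1$ in the other cases. Therefore $I$ is contained in a connected open set $\mathcal D\subset\C$, a union of discs centered on $I$, on which the $\hat u_k$ are holomorphic and decay exponentially in $k$, locally uniformly. For $t\in\mathcal D$ define
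\[
R(t)=-\lim_{N\to\infty}\Big(\sup_{|k|\ge N}\frac{\log|\hat u_k|}{|k|}\Big)^*(t),
\]
where the star denotes upper semicontinuous regularization. Since $-R$ is a decreasing limit of subharmonic functions, \emph{either $R\equiv\infty$ or $R$ is superharmonic in $\mathcal D$} (see \cite{Ra}). Also $R>0$, and $R\le\rho$ on $I$.

If $R(t_1)>\sigma$, then $|\hat u_k(t)|\le e^{-\sigma|k|}$ for all large $k$, uniformly for $t$ near $t_1$. Hence $u$ is holomorphic, and solves \eqref{eq}, in
\[
\Omega=\{(t,z):t\in\mathcal D,\ |\im z|<R(t)\}.
\]
Call a point $(t,z)$ with $|\im z|=R(t)<\infty$ \emph{regular} if $u$ extends holomorphically to a neighborhood of it, and \emph{singular} otherwise. There is a singular point over every $t$ with $R(t)<\infty$. Indeed, otherwise compactness would make $u$ bounded and holomorphic on $\{|t'-t|<\eps,\ |\im z|<R(t)+\eps\}$ for some $\eps>0$. A shift of contour in the formula for $\hat u_k$ would then give $R(t)\ge R(t)+\eps$.

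Call $t_0\in I$ a \emph{good time} if $R(t_0)<\infty$ and there are $\alpha\in(1/\kappa,1)$ and $N>0$ such that
\begin{equation}\label{good}
R(t)\ge R(t_0)-N|t-t_0|^\alpha\qquad\text{for all complex $t$ near $t_0$.}
\end{equation}
Let $E$ be the set of times in $I$ that are not good. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:good}
If $R\not\equiv\infty$, then $E$ has Hausdorff dimension at most $1/\kappa$.
\end{lemma}

\subsection{Incompressible flows}
In a Gevrey norm of positive radius, only nearly parallel frequencies interact strongly, and incompressibility weakens exactly these interactions. The same geometry appears in the cascade constructed in \cite{CLNZ}.

\begin{lemma}\label{lem:null}
Let $d\ge2$, $b=(d+3)/4$ and $\sigma\ge\sigma_1>0$. If $v$ is divergence free and has mean zero, then
\[
\|(I+\Lambda)^{-b}\nabla\cdot(vg)\|_{\sigma,2}\le C(d,\sigma_1)\|v\|_{\sigma,2}\|g\|_{\sigma,2}.
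\]
\end{lemma}

\begin{proof}
Fix $k\ne0$. Write $q=q_\parallel k/|k|+q_\perp$ with $q_\perp\perp k$, and put $\mathfrak d=|q|+|k-q|-|k|$. Since $\hat v_q\cdot q=0$, we have $|\hat v_q\cdot k|\le|\hat v_q||k||q_\perp|/|q|$. By the Cauchy--Schwarz inequality,
\[
e^{2\sigma|k|}\Big|\sum_q(\hat v_q\cdot k)\hat g_{k-q}\Big|^2\le|k|^2S_k\sum_qe^{2\sigma|q|}|\hat v_q|^2\,e^{2\sigma|k-q|}|\hat g_{k-q}|^2,
\qquad S_k=\sum_{q\ne0}\frac{|q_\perp|^2}{|q|^2}e^{-2\sigma_1\mathfrak d}.
\]
It suffices to show that $S_k\le C|k|^{(d-1)/2}$. The triangle inequality gives
\[
\mathfrak d\ge|q|-q_\parallel\ge\frac{|q_\perp|^2}{2|q|},\qquad\mathfrak d\ge2(|q|-|k|)_+ .
\]
For $K\le|q|<2K$, the summand in $S_k$ is therefore at most
\[
CK^{-1}e^{-\sigma_1|q_\perp|^2/(8K)}e^{-2\sigma_1(K-|k|)_+}.
\]
For $\lambda\ge1$, at most $CK(\lambda\sqrt K)^{d-1}$ lattice points satisfy $|q|<2K$ and $|q_\perp|\le\lambda\sqrt K$. So the shell contributes at most $CK^{(d-1)/2}e^{-2\sigma_1(K-|k|)_+}$. Summing over dyadic $K$ completes the proof.
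\end{proof}

\subsubsection*{\bf Proof of Theorem \ref{thm:ns}}
If $R\equiv\infty$, then $u(t,\cdot)$ is entire for all $t$. Otherwise Lemma \ref{lem:good} applies. Let $t_0$ be a good time and $0<\delta<R(t_0)/2$. By Lemma \ref{lem:null}, we may use Lemma \ref{lem:gev} with the second norm and with
\[
n=2,\qquad b=(d+3)/4<\kappa,\qquad\sigma_0=R(t_0)-\delta .
\]
The constants are independent of $\delta$. We obtain
\[
R(t_0+t)\ge R(t_0)-\delta+|t|^{1/\kappa}\qquad\text{for }t\in\Sigma_T,\ t\text{ small}.
\]
Suppose that $T>(2\delta)^\kappa$. Then $R\ge R(t_0)+\delta$ on a quarter of the circle $|t-t_0|=(2\delta)^\kappa$. On the rest of the circle we use \eqref{good}. The mean value inequality for superharmonic functions gives
\[
R(t_0)\ge R(t_0)+\delta/4-N(2\delta)^{\kappa\alpha}.
\]
This is false for small $\delta$, because $\kappa\alpha>1$. Hence $T\le(2\delta)^\kappa$, which means that
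\[
1+\|u(t_0)\|_{R(t_0)-\delta,\,2}\ge c\,\delta^{-(\kappa-b)} .
\]
The left side is thus unbounded as $\delta\to0$, so $\rho(t_0)=R(t_0)$. The exponent $2(\kappa-b)$ equals $(5-d)/2$ for \eqref{ns}, and $2\kappa-5/2$ for the quasi-geostrophic equation. This proves \eqref{nslower}. If \eqref{nsspec} failed, the sum in \eqref{nslower} would be $o(\delta^{-(5-d)/2})$, a contradiction. \qed

\subsection{Growth near the edge}
From now on the equation is of type (A), (B) or (C), and $u$ is not independent of $x$. Let $G_0$ be the part of $G$ of degree $n$. We use the following observation twice.

\smallskip
\noindent(O) \emph{Let $e$ be a real unit vector and $q>0$. Suppose that $W$ is holomorphic in $\{1+\im(e\cdot\zeta)>0\}$, that $|W|\le(1+\im(e\cdot\zeta))^{-q}$, and that $G_0(W)=0$. Then $W\equiv0$.}
\smallskip

Indeed, $W$ depends only on $e\cdot\zeta$, by Liouville's theorem. The equation $G_0(W)=0$ then makes $W^n$ a polynomial, and it vanishes because it decays.

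\begin{lemma}\label{lem:finite}
We have $R\not\equiv\infty$.
\end{lemma}

\begin{proof}
Suppose that $R\equiv\infty$. Choose $t_0\in I$ with $u(t_0,\cdot)$ nonconstant, and a closed disc $\{|t-t_0|\le r_0\}\subset\mathcal D$. For large $\sigma$, let $M_\sigma$ be the maximum of
\[
(r_0-|t-t_0|)^\kappa(\sigma-|y|)^\kappa|u(t,z)|\qquad\text{over }|t-t_0|\le r_0,\ |y|\le\sigma .
\]
Some $\hat u_k(t_0)$ with $k\ne0$ is nonzero, so $M_\sigma\ge ce^{\sigma/2}$. Hence $|y|\ge1$ at a maximum point $(t,z)$. At this point put $h_1=r_0-|t-t_0|$, $h_2=\sigma-|y|$, $e=-y/|y|$, and
\[
W_\sigma(\tau,\zeta)=u(t+h_1\tau,z+h_2\zeta)/u(t,z).
\]
By maximality, $|W_\sigma|\le4^\kappa$ for $|\tau|,|\im\zeta|\le1/2$. Also $|W_\sigma(0,i\lambda e)|\le(1+\lambda)^{-\kappa}$ for small $\lambda>0$, so $|\nabla W_\sigma(0,0)|\ge\kappa$. On the other hand, $W_\sigma$ has period $2\pi/h_2$, which gives
\[
|\nabla W_\sigma(0,0)|\le C\sum_{k\ne0}h_2|k|e^{-h_2|k|/2}.
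\]
Thus $h_2$ stays bounded as $\sigma\to\infty$, and $|y|\to\infty$. Along a subsequence, $W_\sigma(0,\cdot)$ converges to a function $W$ with $W(0)=1$ that obeys the bound in (O) with $q=\kappa$.

Now divide \eqref{eq} by $u(t,z)$. Near $(\tau,\zeta)=0$ the linear terms are $O(h_1^{-1}+h_2^{-\kappa})$. The nonlinear term is $u(t,z)^{n-1}h_2^{-m}(G_0(W_\sigma)+o(1))$. Since $|u(t,z)|=M_\sigma(h_1h_2)^{-\kappa}$ and $M_\sigma\to\infty$, we get $G_0(W)=0$. This contradicts (O).
\end{proof}

Fix a good time $t_0$. Choose $r_0$ so that \eqref{good} holds on the closed disc $\{|t-t_0|\le r_0\}\subset\mathcal D$, and increase $N$ so that $Nr_0^\alpha\ge R(t_0)$. Put
\[
D(t,z)=R(t_0)-|\im z|-N|t-t_0|^\alpha .
\]
Then $\{D>0\}\subset\Omega$.

\begin{lemma}\label{lem:upper}
We have $|u|\le CD^{-s}$ in $\{D>0\}$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_j\to0$ such that $M_j=\max_{D\ge\eps_j}(D-\eps_j)^s|u|$ tends to infinity. Let the maximum be attained at $(t_j,z_j)$, and put $r_j=D(t_j,z_j)-\eps_j$. Then $|u(t_j,z_j)|\to\infty$. Since $u$ is bounded on compact subsets of $\Omega$, it follows that $r_j\to0$ and that $|y_j|$ is bounded below. We may assume that $-y_j/|y_j|\to e$. Because $\kappa\alpha>1$, we have, locally uniformly,
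\[
r_j^{-1}\big(D(t_j+r_j^\kappa\tau,z_j+r_j\zeta)-\eps_j\big)\to1+\im(e\cdot\zeta).
\]
So a subsequence of $u(t_j+r_j^\kappa\tau,z_j+r_j\zeta)/u(t_j,z_j)$ converges to a function $W$ with $W(0,0)=1$ and $|W|\le(1+\im(e\cdot\zeta))^{-s}$. In the rescaled equation the linear terms are bounded, while the coefficient of $G_0$ has modulus $M_j^{n-1}\to\infty$. Hence $G_0(W(0,\cdot))=0$, which contradicts (O).
\end{proof}

\subsection{A Liouville theorem}

\begin{lemma}\label{lem:liou}
Let $a\in\{1,2,3\}$, $n\ge2$, $s=a/(n-1)$ and $\lambda\in\C\setminus\{0\}$. Let $f$ be holomorphic in $\{\re w>0\}$, with
\[
f^{(a)}=\lambda f^n,\qquad M:=\sup(\re w)^s|f(w)|<\infty .
\]
Then $f=B(w-w_*)^{-s}$ for some $B\in\C$ and some $w_*$ with $\re w_*\le0$.
\end{lemma}

\begin{proof}
We may assume that $|\lambda|=1$ and $M>0$. By translation and scale invariance, the functions $\psi_1=f'$ and $\psi_2=wf'+sf$ solve $\psi^{(a)}=q\psi$, where $q=n\lambda f^{n-1}$. Their Wronskian is
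\[
Q=\psi_1\psi_2'-\psi_1'\psi_2=(s+1)f'^2-sff''.
\]
By Cauchy's estimates, $|Q^{(j)}(x)|\le C_jx^{-2s-2-j}$ for $x>0$. We claim that $Q\equiv0$. This is clear if $a=1$. If $a=2$, then $Q$ is constant, and hence zero.

Let $a=3$. Then $Q'=\psi_1\psi_2''-\psi_1''\psi_2$, $Q''=\psi_1'\psi_2''-\psi_1''\psi_2'$ and $Q'''=-qQ$. Therefore
\[
Q(x)=\frac12\int_x^\infty(x'-x)^2q(x')Q(x')\,dx'.
\]
Since $|q(x)|\le nM^{n-1}x^{-3}$, we obtain
\begin{equation}\label{contr}
\sup_{x>0}x^{2s+2}|Q(x)|\le\frac{nM^{n-1}}{(2s+2)_3}\,\sup_{x>0}x^{2s+2}|Q(x)| .
\end{equation}
To bound $M$, choose points $x_j+iy_j$ at which $x_j^s|f(x_j+iy_j)|\to M$. A subsequence of $x_j^sf(x_jw+iy_j)$ converges to a solution $g$ with $|g|\le M(\re w)^{-s}$ and $|g(1)|=M$. The function $h=g/g(1)$ satisfies $h(1)=1$, $|h|\le(\re w)^{-s}$ and $|h'''(1)|=M^{n-1}$. Lemma \ref{lem:third} of the Appendix now gives $nM^{n-1}<(2s+2)_3$. Hence $Q\equiv0$ by \eqref{contr}.

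Finally, $Q=0$ means that $(f^{-1/s})''=0$ wherever $f\ne0$. As $f$ is not constant, $(w-w_*)f'+sf=0$ for some $w_*$. Since $f$ is holomorphic in the half-plane and not identically zero, $\re w_*\le0$.
\end{proof}

\subsection{Rescaling and continuation}
Let $z_0=x_0-iR(t_0)e$, with $e=1$ in case (B). Use the coordinates \eqref{coord} and write $u=u(t,z',w)$. A \emph{frame} consists of a base point $\xi=(t_1,z_1')$, a center $w_1\in\C$, a scale $r\in(0,1]$, and a slope $\nu\in\C^d$ with $e\cdot\nu=0$ and $|\nu|\le1/4$. To a frame and a local branch of $u$ we associate
\[
U(\tau,\zeta',w)=\mu^{-s/2}r^su\big(t_1+r^\kappa\tau,\ z_1'+r\zeta',\ w_1+r(w+\nu\cdot\zeta')\big),\qquad\mu=1-\nu\cdot\nu .
\]
When $d=1$, the variables $\zeta'$ and $\nu$ are absent. In the new variables, $r^2\Delta$ becomes $(\nabla'-\nu\partial_w)\cdot(\nabla'-\nu\partial_w)-\partial_w^2$.

Thus $U$ solves an equation that expresses $\partial_w^\kappa U$ as a polynomial in $U$ and its other derivatives of order at most $\kappa$. The coefficients are constant and bounded uniformly over all frames. The lower order terms of $L$ and $P$ carry positive powers of $r$. For $r=0$ and functions of $w$ alone, the powers of $\mu$ cancel and the equation reduces to
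\begin{equation}\label{ode}
\partial_w^\kappa V=i^mp\,(-\partial_w)^m(V^n)\quad\text{in cases (A), (B)},\qquad V''''=-pV'^2\quad\text{in case (C)}.
\end{equation}
For $A\ne0$, the function $Aw^{-s}$ solves \eqref{ode} exactly when $A$ is an amplitude. The variables $(\tau,\zeta')$ range over a copy of $\C^d$.

\begin{lemma}\label{lem:cont}
Let $V$ be a holomorphic solution of \eqref{ode} in a simply connected domain $\omega\ni1$. Let $U_j$ solve the rescaled equations of frames with scales $r_j\to0$. Suppose that $\partial_w^lU_j(\cdot,1)\to V^{(l)}(1)$ for $0\le l<\kappa$, uniformly on compact subsets of $\C^d$. Then, for each compact set in $\C^d\times\omega$, the functions $U_j$ with large $j$ continue holomorphically to a neighborhood of this set, and converge to $V$ uniformly on it.
\end{lemma}

\begin{proof}
The majorant proof of the Cauchy--Kovalevskaya theorem gives the following. For each $M$ there is $c>0$, independent of the frame, such that Cauchy data on $\{w=w_1\}$ that are holomorphic and bounded by $M$ on a unit polydisc determine a unique holomorphic solution, bounded by $1/c$, on the concentric polydisc of radius $c$ in $\C^{d+1}$.

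Suppose that the hypothesis holds at a point $w_1\in\omega$ in place of $1$. Apply this statement with centers ranging over a compact subset of $\C^d$. By Montel's theorem and uniqueness, the conclusion holds on a disc about $w_1$. The radius of this disc is bounded below when $w_1$ stays in a compact subset of $\omega$.

Now identify $\omega$ conformally with a disc or with the plane, sending $1$ to the origin. Consider the largest centered disc on which the conclusion holds. If it were not all of $\omega$, the local extensions from points near its boundary would patch together and enlarge it.
\end{proof}

\begin{lemma}\label{lem:blow}
Suppose that $(t_0,z_0)$ is singular. Consider the frames with base point $(t_0,0)$, center $0$ and slope $0$. Along a sequence of scales $r\to0$, we have $U\to Aw^{-s}$ locally uniformly in $\C^d\times\{\re w>0\}$, for some amplitude $A$.
\end{lemma}

\begin{proof}
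In these frames $D/r\to\re w$ locally uniformly, because $\kappa\alpha>1$. By Lemma \ref{lem:upper}, a subsequence of the functions $U$ converges to some $V$ with $|V|\le C(\re w)^{-s}$. By Liouville's theorem $V$ is independent of $(\tau,\zeta')$, so it solves \eqref{ode}.

In cases (A) and (B) we integrate \eqref{ode} $m$ times. The constants of integration vanish by decay, and Lemma \ref{lem:liou} applies with $a=\kappa-m$. In case (C) we apply that lemma to $V'$, with $a=3$. In all cases, either $V=0$ or $V=A(w-w_*)^{-s}$ with $A$ an amplitude and $\re w_*\le0$. If $V=0$ or $w_*\ne0$, then $V$ is holomorphic near the ray $[0,\infty)$. Lemma \ref{lem:cont} would then show that $(t_0,z_0)$ is regular. Hence $V=Aw^{-s}$.
\end{proof}

\subsection{The singular manifold}

\begin{lemma}\label{lem:manifold}
If $t_0$ is good and $(t_0,z_0)$ is singular, then alternative (ii) of Theorem \ref{thm:main} holds, with $R(t_0)$ in place of $\rho(t_0)$. Moreover, $|\im z|\ge R(t)$ at all points of $\{\phi=0\}$ near $(t_0,z_0)$.
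\end{lemma}

\begin{proof}
Let $V_*=Aw^{-s}$ be the limit in Lemma \ref{lem:blow}.

\smallskip\noindent\emph{Step 1: the zoom map.}
For a function $V$ holomorphic near $1$, put
\[
\mathcal JV=\big(\partial_w^l(V-V_*)(1)\big)_{0\le l<\kappa}.
\]
For small $X\in\C^\kappa$, let $V_X$ be the solution of \eqref{ode} with $\mathcal JV_X=X$. The linearization of \eqref{ode} at $V_*$ is an Euler equation. With $a=\kappa-m$, it has the solution $w^{-\lambda}$ exactly when
\[
(\lambda+a)_m\big[(\lambda)_a-(s+1)_a\big]=0\quad\text{in cases (A), (B)},\qquad\lambda\big[(\lambda+1)_3-(4)_3\big]=0\quad\text{in case (C)}.
\]
We have the factorizations
\begin{align*}
(\lambda)_2-(s+1)_2&=(\lambda-s-1)(\lambda+s+2),\\
(\lambda)_3-(s+1)_3&=(\lambda-s-1)\big(\lambda^2+(s+4)\lambda+(s+2)(s+3)\big).
\end{align*}
Hence in every case $\lambda=s+1$ is a simple root, corresponding to $V_*'$, and all other roots have $\re\lambda\le0$. Split $X=X^+X_0+X^-$ accordingly, where $X_0$ is the vector of Cauchy data of $V_*'$. Use the norm $|X|=\max(|X^+|,|X^-|)$. For $0<\theta<1$ and small $X$ and $c$,
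\begin{equation}\label{zoom}
F(X,c):=\mathcal J\big[\theta^sV_X(c+\theta\,\cdot)\big]=\theta^{-1}(X^++c)X_0+B_\theta X^-+O_\theta(|X|^2+|c|^2).
\end{equation}
Here $B_\theta$ acts on the second component, and $\|B_\theta\|\to0$ as $\theta\to0$.

Fix a small $\theta$, and then $\eta_0>0$ small in terms of $\theta$. For $|X|\le\eta_0$, the function $V_X$ is holomorphic near the closure of
\[
\omega=\{\theta/4<|w|<4,\ |\arg w|<9\pi/10\},
\]
and $|V_X-V_*|\le C|X|$ there.

\smallskip\noindent\emph{Step 2: improvement of flatness.}
Put $\mathcal B_\ell=\{|\tau|<\ell,\ |\zeta'|<\ell\}$. Call a frame \emph{$(\eta,\ell)$-flat} if $U$ is holomorphic near $\mathcal B_\ell\times\{1\}$ and the function $X(\tau,\zeta')=\mathcal JU(\tau,\zeta',\cdot)$ satisfies $|X|\le\eta$ on $\mathcal B_\ell$.

If $\eta\le\eta_0$, $\ell$ is large and $r$ is small, then $U$ continues to $\mathcal B_{\ell/2}\times\omega$, and there
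\begin{equation}\label{close}
|U(\tau,\zeta',w)-V_{X(\tau,\zeta')}(w)|\le\eps(\ell,r),\qquad\eps(\ell,r)\to0\ \text{ as }\ell\to\infty,\ r\to0 .
\end{equation}
To see this, take a sequence of counterexamples and translate the offending points $(\tau,\zeta')$ to the origin. A subsequence of the functions $X$ converges to a bounded entire function, hence to a constant. Lemma \ref{lem:cont} then gives a contradiction.

Now put $c=-X^+(0)$ and $\nu'=-\nabla'X^+(0)$, so that $|c|\le\eta$ and $|\nu'|\le\eta/\ell$. Define a new frame with the same base point, with center $w_1+rc$, scale $\theta r$ and slope $\nu+\nu'$. Its rescaled function is
\[
\big(1+O(1/\ell)\big)\,\theta^sU\big(\theta^\kappa\tau,\ \theta\zeta',\ c+\theta\nu'\cdot\zeta'+\theta w\big),
\]
where the first factor is a constant. By \eqref{close}, on $\mathcal B_{2\ell}$ the new function $X$ equals
\[
F\big(X(\theta^\kappa\tau,\theta\zeta'),\ c+\theta\nu'\cdot\zeta'\big)+O\big(\eps(\ell,r)+1/\ell\big).
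\]
By Taylor's formula and Cauchy's estimates, on $\mathcal B_{2\ell}$ we have
\[
|X^+(\theta^\kappa\tau,\theta\zeta')+c+\theta\nu'\cdot\zeta'|\le C_1\eta(\theta^\kappa+\theta^2),
\]
with $C_1$ depending only on $d$. Insert this in \eqref{zoom}. Since $\kappa\ge2$, our choice of $\theta$ and $\eta_0$ shows that the new frame is
\[
\big(\eta/2+\eps_1(\ell,r),\ 2\ell\big)\text{-flat},\qquad\text{where }\eps_1(\ell,r)\to0\text{ as }\ell\to\infty,\ r\to0 .
\]

\smallskip\noindent\emph{Step 3: the vertex.}
Choose $\ell_0$ large and $r_*$ small, so that $\eps_1(\ell,r)\le\eta_0/2$ for $\ell\ge\ell_0/2$ and $r\le r_*$. By Lemma \ref{lem:blow}, we may also arrange that the frame with center $0$, scale $r_*$ and slope $0$ is $(\eta_0,\ell_0)$-flat for every base point $\xi$ near $(t_0,0)$.

Iterating Step 2 gives frames with centers $w_l$, scales $r_l=\theta^lr_*$ and slopes $\nu_l$. They are $(\eta_l,2^l\ell_0)$-flat, where $\eta_l\le\eta_0$ and $\eta_l\to0$ uniformly in $\xi$. Also
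\[
|w_{l+1}-w_l|\le\eta_lr_l,\qquad|\nu_{l+1}-\nu_l|\le2^{-l}\eta_0/\ell_0 .
\]
So the slopes remain small, and $w_l\to\gamma(\xi)$ and $\nu_l\to\nu(\xi)$ for some limits. The $l$-th frame continues $u(\xi,\cdot)$ to the annular sector
\[
r_{l+1}/2\le|w-\gamma(\xi)|\le2r_l,\qquad|\arg(w-\gamma(\xi))|\le4\pi/5 .
\]
Consecutive continuations agree on their connected overlap. Thus $u(\xi,\cdot)$ continues from the point $w=r_*$ of the tube to the sector
\[
S(\gamma)=\{0<|w-\gamma|<2r_*,\ |\arg(w-\gamma)|<4\pi/5\},\qquad\gamma=\gamma(\xi).
\]
By \eqref{close}, uniformly in $\xi$,
\begin{equation}\label{vertex}
u(\xi,w)=\big(A+o(1)\big)\big(1-\nu(\xi)\cdot\nu(\xi)\big)^{s/2}(w-\gamma(\xi))^{-s}\qquad\text{as }w\to\gamma(\xi).
\end{equation}

For $|\gamma|\le C\eta_0r_*$, the sector $S(\gamma)$ is star-shaped with respect to $r_*$. This has two consequences. First, the continuation agrees with $u$ wherever the sector meets the tube, which is convex. By \eqref{vertex}, the vertex therefore satisfies $|\im z|\ge R(t)$. Second, there is only one such $\gamma$ for which $u(\xi,\cdot)$ continues to $S(\gamma)$ and tends to infinity at $\gamma$. Indeed, if there were two, one of them would lie in the sector of the other. The two continuations would agree along the segment joining it to $r_*$, and only one of them would be bounded there.

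\smallskip\noindent\emph{Step 4: holomorphic dependence.}
Fix $\xi=(t_1,z_1')$ and a large $l$. Let $\tilde\xi=(t_2,z_2')$, with $|t_2-t_1|\le r_l^\kappa$ and $|z_2'-z_1'|\le r_l$. For $j\le l$, move the $j$-th frame of $\xi$ to the base point $\tilde\xi$ and the center $w_j+\nu_j\cdot(z_2'-z_1')$. This translates $U$ in $(\tau,\zeta')$, so the moved frame is $(\eta_j,2^{j-1}\ell_0)$-flat. Consecutive centers differ by at most $2\eta_0r_j$.

Continue the iteration from the $l$-th moved frame. As in Step 3 this produces a vertex, which equals $\gamma(\tilde\xi)$ by uniqueness. Therefore
\[
\gamma(\tilde\xi)=\gamma(\xi)+\nu_l\cdot(z_2'-z_1')+o(r_l)\qquad\text{as }l\to\infty .
\]
Hence $\gamma$ is continuous, and $\nabla\gamma=\nu$. Each annular continuation is jointly holomorphic in $(\xi,w)$ by Step 2. So $u$ is jointly holomorphic where $0<|\phi|<r_*$ and $|\arg\phi|<3\pi/4$.

Since $s\le3$, the function $w^{-s}-1$ has exactly one zero in $|w-1|\le1/2$, and this zero is simple. Let $h>0$ be small. By \eqref{vertex}, the smallness of $\nu$ and Rouch\'e's theorem, the equation $u(\xi,w)=Ah^{-s}$ has exactly one root $\gamma_h(\xi)$ in the disc $|w-\gamma(\xi)-h|<h/2$, and it is simple. By the implicit function theorem and the continuity of $\gamma$, the function $\gamma_h$ is holomorphic. As $|\gamma_h-\gamma|\le2h$, the function $\gamma$ is holomorphic too.

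It remains to check that $\gamma(t_0,0)=0$. The vertex is outside the tube, so $\re\gamma(t_0,0)\le0$. If $\gamma(t_0,0)\ne0$, then $w=0$ would lie in the sector, and $(t_0,z_0)$ would be regular.
\end{proof}

\subsubsection*{\bf Proof of Theorem \ref{thm:main}}
By Lemmas \ref{lem:finite} and \ref{lem:good}, the set $E$ has dimension at most $1/\kappa$. Let $t_0$ be good. There is a singular point over $t_0$, and $u(t_0,\cdot)$ is unbounded near it by Lemma \ref{lem:manifold}. Hence $\rho(t_0)=R(t_0)$, and the alternative (i)--(ii) follows. It remains to show that $R$ is Lipschitz in a complex neighborhood of $t_0$. All nearby real times are then good, so $E$ is closed.

Cover the edge at time $t_0$, modulo periods, by finitely many small neighborhoods, each relatively compact in one where (i) or (ii) holds. In case (B), include the mirror images. The last assertion of Lemma \ref{lem:manifold} and lower semicontinuity show that $R$ is continuous at $t_0$.

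Let $t$ be near $t_0$, and let $(t,z)$ be singular. This point lies in a neighborhood of type (ii), but not in the sector where $u$ is holomorphic. So either $\phi(t,z)=0$ or $\re\phi(t,z)<0$. In the second case, the point $z-i\phi(t,z)e$ would lie on $\{\phi=0\}$ and inside the tube, which is impossible. Thus $\phi(t,z)=0$.

For any $t_1$ near $t_0$, the same hypersurface contains a point $(t_1,z_1)$ with $|z_1-z|\le C|t_1-t|$. Consequently
\[
R(t_1)\le|\im z_1|\le R(t)+C|t_1-t|,
\]
which is the required Lipschitz bound. \qed

\subsubsection*{\bf Proof of Theorem \ref{thm:fourier}}
By (ii), the singular points on the lower edge at time $t_0$ are isolated. They form a closed periodic set, so they are finite in number modulo $2\pi$. Each gives a holomorphic function $z_j(t)$, with $\phi=-i(z-z_j(t))$. The preceding proof shows that $\rho(t)=\min_j|\im z_j(t)|$ for real $t$ near $t_0$.

All other points of the lower edge are regular. So for some small $\eps>0$, and all $t$ near $t_0$, we may move the contour in
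\[
\hat u_k(t)=\frac1{2\pi}\int u(t,z)e^{-ikz}\,dz
\]
down to the line $\im z=-\rho(t_0)-\eps$, with a detour above each $z_j(t)$. The detour consists of segments of the rays $\arg\phi=\pm2\pi/3$, joined by an arc of the circle $|\phi|=1/k$. We may assume that $|\im z_j(t)|<\rho(t_0)+\eps/2$. Then the horizontal parts contribute $O(e^{-(\rho(t_0)+\eps)k})$, which is negligible.

On the $j$-th detour substitute $\phi=v/k$. By \eqref{profile} and dominated convergence, its contribution is
\[
k^{s-1}e^{-ikz_j(t)}\Big(\frac{A_j}{2\pi i}\int_{\mathcal H}v^{-s}e^v\,dv+o(1)\Big)=\frac{k^{s-1}}{\Gamma(s)}\big(A_j+o(1)\big)e^{-ikz_j(t)},
\]
uniformly in $t$, where $\mathcal H$ is a Hankel contour. This is the transfer argument of Flajolet and Odlyzko \cite{FO}. \qed

\section{PROOF OF APPLICATIONS}

The entries of the table follow from the definitions of $s$ and $A$.

\subsubsection*{\bf Proof of Corollary \ref{cor}}
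Write the nearest singularities as $x_j-i\rho$ for $1\le j\le J_0$, and put $a_k=\sum_{j\le J_0}A_je^{-ikx_j}$. By \eqref{asym},
\[
|\hat u_{\pm k}(t)|^2=\Gamma(s)^{-2}k^{2s-2}e^{-2\rho k}\big(|a_k|^2+o(1)\big).
\]
The numbers $e^{-ix_j}$ are distinct, so their Vandermonde matrix is invertible. Hence the sum of $|a_k|^2$ over any $J_0$ consecutive indices is bounded below. This proves the first assertion.

For the second, let $b_k=k^{2\beta+2s-2}e^{-2\rho k}$. This sequence is unimodal in $k$. As $\beta\to\infty$, Stirling's formula gives
\[
\sum_{k\ge1}b_k\sim\frac{\Gamma(2\beta+2s-1)}{(2\rho)^{2\beta+2s-1}},\qquad\max_kb_k=o\Big(\sum_kb_k\Big).
\]
The sequence $|a_k|^2-J_0|A|^2$ has bounded partial sums. Summation by parts therefore yields
\[
\sum_kb_k\big(|a_k|^2+o(1)\big)\sim J_0|A|^2\sum_kb_k .
\]
Parseval's identity completes the proof. \qed

\section{APPENDIX}

\subsection{Proof of Lemma \ref{lem:good}}
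By the Riesz decomposition theorem \cite{Ra}, on any disc relatively compact in $\mathcal D$ we have
\[
R(t)=H(t)-\int\log|t-t'|\,d\mathfrak m(t'),
\]
where $H$ is harmonic and $\mathfrak m$ is a finite positive measure. Fix $\alpha\in(1/\kappa,1)$. By the Vitali covering lemma, the set of points $t_0$ with $\sup_rr^{-\alpha}\mathfrak m(B(t_0,r))=\infty$ has zero $\alpha$-dimensional Hausdorff measure. At any other point of the disc, $R(t_0)<\infty$. Moreover, with $h=|t-t_0|$ small,
\[
R(t_0)-R(t)\le Ch+\int\log\Big(1+\frac h{|t_0-t'|}\Big)d\mathfrak m(t')=Ch+\int_0^\infty\frac{h\,\mathfrak m(B(t_0,r))}{r(r+h)}\,dr\le C'h^\alpha .
\]
So $E$ has dimension at most $\alpha$. Letting $\alpha$ decrease to $1/\kappa$ proves the lemma. \qed

\subsection{A bound for the third derivative}

\begin{lemma}\label{lem:third}
Let $n\ge2$ be an integer and $s=3/(n-1)$. Let $h$ be holomorphic in $\{\re w>0\}$, with $h(1)=1$ and $|h|\le(\re w)^{-s}$. Then
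\[
n|h'''(1)|<(2s+2)(2s+3)(2s+4).
\]
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean over $\vartheta\in[0,2\pi]$. For $0<r<1$ put $b(\vartheta)=(1+r\cos\vartheta)^{-s}$, so that $|h(1+re^{i\vartheta})|\le b(\vartheta)$.

Suppose first that $n=2$ or $n=3$, and take $r=3/5$. Cauchy's estimate gives $|h'''(1)|\le6r^{-3}\langle b\rangle$, where $6r^{-3}<28$. Also
\[
\langle(1+r\cos\vartheta)^{-3}\rangle=\frac{1+r^2/2}{(1-r^2)^{5/2}}<1.9^2 .
\]
For $n=2$ we have $s=3$, and $n|h'''(1)|<203<720$. For $n=3$ we have $s=3/2$, and the Cauchy--Schwarz inequality gives $n|h'''(1)|<160<210$.

Now let $n\ge4$, so that $s\le1$, and take $r=4/5$. Average $h(1+re^{i\vartheta})$ against the nonnegative weight $1+\cos(3\vartheta+\arg h'''(1))$. This gives
\[
1+\frac{r^3}{12}|h'''(1)|\le\langle b\rangle+|\langle b\cos3\vartheta\rangle| .
\]
Here $b=(5/4)^s|1+e^{i\vartheta}/2|^{-2s}$. The numbers $c_j=(s)_j/j!$ are nonincreasing, with $c_1=s$, and $(5/4)^s\le1+s/4$. The binomial series therefore gives
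\begin{align*}
\langle b\rangle-1&=(5/4)^s\sum_{j\ge0}c_j^24^{-j}-1\le\Big(1+\frac s4\Big)\Big(1+\frac{s^2}3\Big)-1=\frac{s(s+1)(s+3)}{12},\\
|\langle b\cos3\vartheta\rangle|&=\frac{(5/4)^s}8\sum_{j\ge0}c_jc_{j+3}4^{-j}\le\Big(1+\frac s4\Big)\Big(1+\frac s3\Big)\frac{c_3}8\le\frac5{16}\cdot\frac{s(s+1)(s+3)}{12}.
\end{align*}
Since $n=(s+3)/s$, we conclude that
\[
n|h'''(1)|\le\frac{125}{64}\cdot\frac{21}{16}(s+1)(s+3)^2<\frac83(s+1)(s+3)^2\le4(s+1)(s+2)(2s+3).\qedhere
\]
\end{proof}

\end{document}
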